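# The zero-rate threshold for adversarial bit deletions is √2 − 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that binary codes of positive rate cannot correct more than a √2 − 1 fraction of worst-case deletions. This matches the construction of Bukh, Guruswami and Håstad, and so determines the zero-rate threshold. The best previous upper bound, due to Guruswami, He and Li, was 1/2 − 10⁻⁴⁰. We also determine the threshold for codes of every fixed relative weight.

## 1. Introduction

Write $\mathrm{LCS}(X,Y)$ for the length of a longest common subsequence of two words. A code $\mathcal C\subseteq\{0,1\}^n$ corrects $t$ deletions if and only if $\mathrm{LCS}(X,Y)<n-t$ for all distinct $X,Y\in\mathcal C$. The *zero-rate threshold* $\delta^*$ is the supremum of all $\delta$ for which codes of size $2^{\Omega(n)}$ correcting $\delta n$ deletions exist for infinitely many $n$.

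### Previous results

The bound $\delta^*\le 1/2$ is trivial. The problem of determining $\delta^*$ is implicit in the work of Ullman [U] and was raised explicitly by Kash, Mitzenmacher, Thaler and Ullman [KMTU]. The best known bounds were

$$\sqrt2-1\ \le\ \delta^*\ \le\ \tfrac12-10^{-40}.$$

The lower bound is due to Bukh, Guruswami and Håstad [BGH]. The upper bound is due to Guruswami, He and Li [GHL], following work of Bukh and Ma [BM]. The problem is still listed as open in the 2026 paper [CDR].

### New results

Define

$$f(w)=\begin{cases}2-2\sqrt{2w(1-w)},& 1/3\le w\le 2/3,\\ \max(w,1-w),&\text{otherwise.}\end{cases}$$

The pieces agree in value and derivative at $1/3$ and $2/3$. Thus $f$ is convex and continuous on $[0,1]$, with minimum $f(1/2)=2-\sqrt2$.

**Theorem 1.** For every $\varepsilon>0$ there is a constant $A$ such that the following holds for all large $n$. Every set of more than $2^{(\log n)^A}$ words in $\{0,1\}^n$ contains distinct words $X,Y$, with the same number $wn$ of ones, such that

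$$\mathrm{LCS}(X,Y)\ \ge\ (f(w)-\varepsilon)n\ \ge\ (2-\sqrt2-\varepsilon)n .$$

**Theorem 2.** For every $w\in(0,1)$ and $\varepsilon>0$ there is $\alpha>0$ such that, for all large $n$, there are at least $2^{\alpha n}$ words in $\{0,1\}^n$, each with $\lfloor wn\rfloor$ ones, whose pairwise LCS is at most $(f(w)+\varepsilon)n$.

Theorem 1 is the main result. Theorem 2 extends the balanced construction of [BGH] to all weights. Together they give the following.

**Corollary 3.** $\delta^*=\sqrt2-1$. For codes of relative weight $w\in(0,1)$, the zero-rate threshold is $2\sqrt{2w(1-w)}-1$ if $1/3\le w\le 2/3$, and $\min(w,1-w)$ otherwise.

### Method

Our reduction to two codewords loosely parallels the converse strategy that Zhang, Jaggi and Budkuley [ZJB] developed for arbitrarily varying channels, building on [WBBJ]. They reduce an arbitrary large code to tuples of codewords whose joint statistics are *completely positive*, that is, conditionally i.i.d. given a time-sharing variable. The attack is then chosen separately for each value of that variable. Permutation symmetry keeps it within the adversary's budget.

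Here the analogue of the time-sharing variable is the index of a block. The statistics record the sizes of the bracket pairs at each position, as well as the letter. A random shift makes two codewords look conditionally independent. Their symmetry lets us use an asymmetric attack twice, with the roles exchanged, so that both words lose the same number of bits. We prove this reduction directly. It uses regularity for words [APP], and the ideas of pigeonholing on multiscale statistics and shifting at random from [GHL].

The new ingredient is the attack itself (Lemma 4). We replace short, well-bracketed factors of length $2\ell$ by $\ell$ wildcards. We read 0 as the opening bracket in one word and 1 as the opening bracket in the other. With these opposite conventions, position-by-position agreement of the contracted words yields a common subsequence of the original words.

To see where the constant comes from, suppose two balanced words of length $n$ each have $pn$ pairs contracted. Each contracted word has length $(1-p)n$ and contains $(1/2-p)n$ copies of each letter. If the two look independent, they agree in

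$$\frac{1/2-p^2}{1-p}\,n$$

positions. At $p=1-1/\sqrt2$ this equals $(2-\sqrt2)n$.

**Notation.** A *factor* is a contiguous subword. We write $X[J]$ for the factor on an interval $J$, and $|X|_c$ for the number of letters $c$ in $X$. We put $\bar c=1-c$.

## 2. Contracting brackets to wildcards

Fix $c\in\{0,1\}$. A *$c$-Dyck word of size $\ell\ge0$* has $\ell$ copies of each letter, and each of its prefixes has at least as many letters $c$ as letters $\bar c$.

**(D)** A $c$-Dyck word of size $\ell$ contains $c^a\bar c^{\,b}$ as a subsequence whenever $a+b\le\ell$.

Indeed, the shortest prefix with $a$ letters $c$ has at most $a$ letters $\bar c$, so at least $\ell-a$ letters $\bar c$ follow it.

A pair of positions $i<j$ is a *$c$-arc* of $X$ if $X[i,j]=cD\bar c$ for some $c$-Dyck word $D$. Its *size* is $(j-i+1)/2$. The $c$-arcs are the matched pairs when $c$ is read as "(" and $\bar c$ as ")". We use three standard properties of bracket matching.

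* **(B1)** Each position is an end of at most one $c$-arc. Two $c$-arcs span nested or disjoint intervals. Each position strictly inside a $c$-arc is an end of a smaller $c$-arc nested in it.
* **(B2)** The $c$-arcs of a factor $X[J]$ are the $c$-arcs of $X$ with both ends in $J$.
* **(B3)** The unmatched letters of a word form a subsequence $\bar c^{\,a}c^b$. Some prefix has exactly $a$ more letters $\bar c$ than $c$, and some suffix has exactly $b$ more letters $c$ than $\bar c$.

For real $K\ge1$, the *$(c,K)$-contraction* of $X$ is the word over $\{0,1,*\}$ obtained as follows: for every $c$-arc of size less than $K$, delete its 0 and replace its 1 by $*$.

By (B1), the maximal such arcs span disjoint $c$-Dyck factors. Such a factor of size $\ell$ becomes $\ell$ consecutive stars, which we call a *window*. Every star lies in exactly one window, and every window has length less than $K$. For example, the $(0,3)$-contraction of `100110010` is `1**0*0`.

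**(W)** If the $(c,K)$-contraction has $c$ at position $i$ and $\bar c$ at position $i'>i$, then $i'-i\ge K$.

To prove this, we may assume that only stars lie between $i$ and $i'$. These two letters are then the ends of a factor $cD\bar c$ of $X$, where $D$ is $c$-Dyck of size $i'-i-1$. They therefore form an arc of size $i'-i$. This arc was not contracted, so its size is at least $K$.

Say that two symbols *agree* unless one is 0 and the other is 1.

**Lemma 4.** Let $L\ge1$, $\eta>0$ and $K,K'\in[L,(1+\eta)L]$. Let $U$ be the $(c,K)$-contraction of $X$, and let $V$ be the $(\bar c,K')$-contraction of $Y$. For an integer $h$, let $M(h)$ be the number of indices $i$ for which $U_i$ and $V_{i+h}$ exist and agree. Then

$$\mathrm{LCS}(X,Y)\ \ge\ M(h)-\eta\,(|X|+|Y|).$$

*Proof.* By complementing both words we may assume $c=0$. Re-index $V$ so that $h=0$.

The *core* of a window consists of its first $\lceil L\rceil$ positions, or all of them if it is shorter. Two positions in the same core differ by less than $L$. A window of length $\ell$ has at most $\eta\ell$ positions outside its core.

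Start with the agreeing indices, and remove those that lie in a window of $U$ or $V$ but outside its core. The remaining set $S$ satisfies

$$|S|\ge M(h)-\eta(|X|+|Y|).$$

We construct a common subsequence $z=(z_i)_{i\in S}$.

Call $i\in S$ *forced* if at least one of $U_i,V_i$ is a letter, and let $z_i$ be that letter. It is well defined because the symbols agree. Extend $z$ constantly before the first forced index and after the last one. If there is no forced index, let $z$ be constant.

Now let $i<i'$ be consecutive forced indices. Define $z$ on the elements of $S$ between them as follows.

1. **If $z_i=z_{i'}$,** use this common value.

2. **If $z_i=1$ and $z_{i'}=0$,** then $i$ and $i'$ do not lie in the same window of $U$. Otherwise both would lie in its core, giving $i'-i<L$. Also $U_i=U_{i'}=*$ would force $V_i=1$ and $V_{i'}=0$, contradicting (W) for $V$. Assign 1 to the intermediate indices in the same $U$-window as $i$ (there are none if $U_i$ is a letter), and assign 0 to the rest. The one change from 1 to 0 then occurs between indices that do not share a $U$-window.

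3. **If $z_i=0$ and $z_{i'}=1$,** then (W) for $U$ shows in the same way that $i$ and $i'$ do not lie in the same window of $V$. Assign 0 to the intermediate indices in the same $V$-window as $i$, and assign 1 to the rest. The one change from 0 to 1 occurs between indices that do not share a $V$-window.

Thus $z$ never changes from 1 to 0 inside a $U$-window. On a $U$-window of length $\ell$ it has the form $0^a1^b$ with $a+b\le\ell$. By (D), this is a subsequence of the 0-Dyck factor of $X$ that produced the window. Outside the $U$-windows we have $z_i=U_i$. Hence $z$ is a subsequence of $X$.

Likewise, $z$ has the form $1^a0^b$ on each $V$-window, so it is a subsequence of $Y$. ∎

## 3. Two codewords with the same conditional statistics

Fix a small $\eta>0$. The *scale* of an arc of size $\ell$ is $\lfloor\log_{1+\eta}\ell\rfloor$.

The *type* of position $i$ in $X\in\{0,1\}^n$ is the triple $(X_i,\kappa_0,\kappa_1)$. Here $\kappa_c$ is the scale of the $c$-arc of $X$ with an end at $i$, or $\infty$ if there is none. The set $\mathcal T$ of possible types has size $O_\eta(\log^2n)$.

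For an interval $I$, let $\mu_{X,I}$ be the empirical distribution of the types of its positions. Say that $X$ is *regular on $I$* if, for every interval $J\subseteq I$ and every $E\subseteq\mathcal T$,

$$\Bigl|\,\#\{i\in J:\ i\text{ has type in }E\}-\mu_{X,I}(E)\,|J|\,\Bigr|\ \le\ \eta|I| .$$

Put

$$b=\lceil4/\eta\rceil,\qquad T=\lceil2\eta^{-4}\ln|\mathcal T|\rceil,\qquad n'=b^T\lfloor n/b^T\rfloor .$$

Then $b^T=(\log n)^{O_\eta(1)}$, so $n'=n-o(n)$. For $0\le j\le T$, split $\{1,\dots,n'\}$ into $b^j$ equal intervals, called the *blocks of level $j$*.

**Lemma 5.** There is $A=A(\eta)$ such that the following holds for large $n$. Any set of more than $2^{(\log n)^A}$ words in $\{0,1\}^n$ contains distinct $X,Y$ of equal weight for which, at some level $j<T$:

* $\mu_{X,I}=\mu_{Y,I}$ for every block $I$;
* both words are regular on all but a $2\eta$ fraction of the blocks.

*Proof.* Fix a word $X$. Choose a uniform position in $\{1,\dots,n'\}$. Let $\tau$ be its type and $I_j$ its block of level $j$.

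The entropies $H(\tau\mid I_j)$, measured in nats, are nonincreasing in $j$ and lie in $[0,\ln|\mathcal T|]$. So for some $j=j(X)<T$,

$$\mathbb E\,D(\mu_{X,I_{j+1}}\,\|\,\mu_{X,I_j})=H(\tau\mid I_j)-H(\tau\mid I_{j+1})\le\eta^4/2 .$$

For a block $I$ of level $j$, let $\Delta(I)$ be the average total variation distance between $\mu_{X,I}$ and the distributions on its $b$ sub-blocks. Pinsker's and Jensen's inequalities give $\mathbb E\,\Delta(I_j)\le\eta^2/2$. By Markov's inequality, $\Delta(I)\le\eta/2$ for all but an $\eta$ fraction of the blocks.

The word $X$ is regular on each such block. Indeed, an interval $J\subseteq I$ consists of whole sub-blocks and at most two partial ones. Its discrepancy is therefore at most $(\Delta(I)+2/b)|I|\le\eta|I|$.

Record the weight of $X$, the level $j(X)$, and the distributions $\mu_{X,I}$ at that level. The number of possible records is at most

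$$T(n+1)^{1+|\mathcal T|b^T}\le2^{(\log n)^A}$$

for a suitable $A$. Two words with the same record satisfy the lemma. ∎

## 4. Proof of Theorem 1

In this section $\eta$ is smaller than a suitable absolute constant. All constants in $O(\cdot)$ are absolute.

**Lemma 6.** Let $X$ and $Y$ be regular on an interval $I$ of length $m\ge1/\eta$, with $\mu_{X,I}=\mu_{Y,I}=\mu$. Let $w$ be their common density of ones on $I$. Then

$$\mathrm{LCS}(X[I],Y[I])\ \ge\ \bigl(f(w)-O(\sqrt\eta)\bigr)m .$$

*Proof.* If $w\notin[1/3,2/3]$, match the majority letters. Complementing both words only permutes the types, so we may assume $1/3\le w\le1/2$. Put

$$p=1-\sqrt{2w(1-w)},\qquad \sigma=w^2+(1-w)^2,\qquad p'=p-2\eta .$$

Then $f(w)=2p$ and $\sigma=2p-p^2$. Also $1-1/\sqrt2\le p\le1/3\le w$, so $p'>0$.

**Step 1: almost all ones are matched locally.** For either word, either $c$, and every interval $J\subseteq I$,

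$$\text{at most }2\eta m\text{ ones in }J\text{ are not ends of }c\text{-arcs contained in }J. \tag{1}$$

By (B2) and (B3), the number of these ones is the excess of ones over zeros in some interval $J'\subseteq J$. By regularity, this excess is at most $2(w|J'|+\eta m)-|J'|\le2\eta m$.

**Step 2: choice of the scale.** For integers $\kappa\ge0$, define

$$\Phi_c(\kappa)=\mu\{\text{the letter is }1\text{ and }\kappa_c<\kappa\}.$$

We have $\Phi_c(0)=0$. By (1) with $J=I$, we have $\Phi_c(\kappa)\ge w-2\eta\ge p'$ for large $\kappa$.

Let $\kappa\ge0$ be least such that $\Phi_c(\kappa+1)\ge p'$ for some $c$, and fix this $c$. Put

$$d=\Phi_c(\kappa+1),\qquad e=\Phi_{\bar c}(\kappa),\qquad L=(1+\eta)^\kappa .$$

The minimality of $\kappa$ gives

$$0\le e<p'\le d\le w. \tag{2}$$

We use two contractions.

* The *heavy* contraction has parameters $(c,(1+\eta)L)$. It contracts the $c$-arcs of scale less than $\kappa+1$. We call $d$ its rate.
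* The *light* contraction has parameters $(\bar c,L)$. It contracts the $\bar c$-arcs of scale less than $\kappa$. We call $e$ its rate.

Lemma 4 applies whenever one word undergoes the heavy contraction and the other the light one.

**Step 3: the contracted words are homogeneous.** Let $Z\in\{X,Y\}$, let $J\subseteq I$ be an interval, and let $U$ be obtained from $Z[J]$ by one of the two contractions. Write $g\in\{d,e\}$ for its rate, and define the probability vector

$$(\pi^g_0,\pi^g_1,\pi^g_*)=\frac{(1-w-g,\ w-g,\ g)}{1-g}.$$

We claim that

$$|U|=(1-g)|J|+O(\eta m), \tag{3}$$

and that every factor $F$ of $U$ satisfies

$$|F|_a=\pi^g_a\,|F|+O(\eta m)\qquad(a\in\{0,1,*\}). \tag{4}$$

Call an arc of $Z$ *short* if it has the orientation and a size that this contraction acts on. Let $J'$ be an initial part of $J$.

By regularity, $g|J'|+O(\eta m)$ ones in $J'$ are ends of short arcs. By (1), the number of short arcs contained in $J'$ is also $g|J'|+O(\eta m)$. Applying (1) to $J'$ and to $J\setminus J'$ shows that at most $4\eta m$ short arcs have one end in each.

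Hence, up to errors $O(\eta m)$, the prefix of $U$ coming from $J'$ contains $g|J'|$ stars, $(w-g)|J'|$ ones and $(1-w-g)|J'|$ zeros. Taking $J'=J$ gives (3). Every prefix of $U$ arises from some $J'$, so (4) holds for prefixes. Taking differences gives (4) for all factors.

**Step 4: two pairs with exchanged roles.** Put

$$N=\frac{(1-d)(1-e)}{2-d-e}\,m,\qquad\text{so that}\qquad\frac N{1-d}+\frac N{1-e}=m .$$

Since $d,e\le1/2$, we have $N\ge m/4$. Let $m_1=\lfloor N/(1-d)\rfloor$ and $m_2=m-m_1$. Write

$$X[I]=X'X'',\qquad Y[I]=Y'Y'',\qquad |X'|=|Y''|=m_1,\quad |X''|=|Y'|=m_2 .$$

Apply the heavy contraction to $X'$ and $Y''$, and the light contraction to $X''$ and $Y'$. By (3) and $\eta m\ge1$, all four contracted words have length $N+O(\eta m)$.

Let $U$ and $V$ be the contractions of $X'$ and $Y'$. Put $h_0=\lceil\sqrt\eta\,m\rceil$, and choose $h$ uniformly from $\{0,\dots,h_0-1\}$. Let

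$$N'=\min(|U|,|V|)-h_0=N+O(\sqrt\eta\,m).$$

For each $i\le N'$, (4) shows that $V_{i+h}=a$ with probability $\pi^e_a+O(\sqrt\eta)$. Summing over $i\le N'$ and applying (4) to $U[1,N']$ gives

$$\mathbb E\,M(h)\ \ge\ N\bigl(1-\pi^d_0\pi^e_1-\pi^d_1\pi^e_0\bigr)-O(\sqrt\eta\,m).$$

Direct expansion shows that

$$(1-d)(1-e)-(1-w-d)(w-e)-(w-d)(1-w-e)=\sigma-de .$$

Choose $h$ with $M(h)\ge\mathbb E\,M(h)$. Lemma 4 now gives

$$\mathrm{LCS}(X',Y')\ \ge\ \frac{\sigma-de}{2-d-e}\,m-O(\sqrt\eta\,m).$$

This fraction is at least $p'$, because

$$\sigma-de-p'(2-d-e)=\bigl(\sigma-2p'+p'^2\bigr)+(d-p')(p'-e)\ \ge\ 0 .$$

The first term is nonnegative since $\sigma=2p-p^2$ and $0<p'<p<1$. The second is nonnegative by (2).

Thus $\mathrm{LCS}(X',Y')\ge pm-O(\sqrt\eta\,m)$. The same argument applies to the pair $(Y'',X'')$. Concatenating the two common subsequences proves the lemma. ∎

*Proof of Theorem 1.* Take $X$, $Y$ and $j$ from Lemma 5, and let $wn$ be their weight. The blocks of level $j$ have length $m=n'/b^j$, which is at least $1/\eta$ for large $n$. Let $w_I$ be the common density of ones on block $I$.

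Apply Lemma 6 to each block on which both words are regular, and concatenate the common subsequences. Since $f\le1$,

$$\mathrm{LCS}(X,Y)\ \ge\ m\sum_I f(w_I)-2\eta n-O(\sqrt\eta\,n),$$

where the sum runs over all blocks of level $j$.

The average of the $w_I$ is $w+o(1)$. By convexity and uniform continuity of $f$, the right side is at least $(f(w)-O(\sqrt\eta)-o(1))n$. Choose $\eta$ small in terms of $\varepsilon$. ∎

Together with the lower bound of [BGH], this already proves $\delta^*=\sqrt2-1$.

## 5. Proof of Theorem 2

We use an asymmetric version of the "dirty runs" construction of [BGH], together with their concatenation scheme.

### Inner words

Take positive integers with $a_0^2+a_1^2=r^2$, and put

$$s=a_0+a_1+2r,\qquad w_c=\frac{a_c+r}{s},\qquad p=\frac rs .$$

Then $w_0+w_1=1$ and $1/3<w_1<2/3$. The identity $(w_0-p)^2+(w_1-p)^2=p^2$ is equivalent to $(1-p)^2=2w_0w_1$, so $2p=f(w_1)$. Rational points are dense on the unit circle, so the possible values of $w_1$ are dense in $[1/3,2/3]$.

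For positive integers $u,v$, a *$c$-segment* is the word

$$\bigl(c^{(a_c+r)u}\ \bar c^{\,a_cu}\bigr)^{a_cv}.$$

Its letters $\bar c$ are called *dirt*. A *period* is a 0-segment followed by a 1-segment. The number of letters $c$ in a period is

$$uv\bigl(a_c(a_c+r)+a_{\bar c}^2\bigr)=uvr(a_c+r).$$

So a period has length $uvrs$, the letter $c$ has density $w_c$ in it, and dirt has density $p$.

Fix integers $Q,R\ge2$. For $1\le i\le Q$, let $Z_i$ consist of $R^i$ periods with $u=R^i$ and $v=R^{2Q+1-2i}$. Every $Z_i$ has length $\ell=rsR^{2Q+1}$, and its period has length $\ell/R^i$.

**Lemma 7.** If $i<j$, $F$ is a factor of $Z_i$, and $G$ is a factor of $Z_j$, then

$$\mathrm{LCS}(F,G)\le p(|F|+|G|)+(r+4)\ell/R .$$

*Proof.* Write $\operatorname{dirt}(F)$ for the number of dirt positions in $F$.

First suppose that $F$ lies in one $c$-segment and that all letters of $G$ are equal. We claim that

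$$\mathrm{LCS}(F,G)\le\operatorname{dirt}(F)+\frac p{w_c}|G|_c+rR^i. \tag{5}$$

This is clear if $G$ consists of letters $\bar c$. Otherwise the LCS is at most $|G|_c$, and also at most

$$|F|_c\le\frac{a_c+r}{a_c}\operatorname{dirt}(F)+(a_c+r)R^i .$$

Averaging these two bounds with weights $r/(a_c+r)=p/w_c$ and $a_c/(a_c+r)$ gives (5).

Next let $G$ be any factor of $Z_j$, with $F$ still in one segment. Then $G$ has at most $|G|/R^j+2$ runs, and $|G|_c\le w_c|G|+\ell/R^j$. Split an optimal alignment at the run boundaries of $G$ and sum (5):

$$\mathrm{LCS}(F,G)\le\operatorname{dirt}(F)+p|G|+\frac{r|G|}{R}+\frac{\ell}{R^j}+2rR^i .$$

Finally, a general $F$ meets at most $2R^i$ segments, and $\operatorname{dirt}(F)\le p|F|+\ell/R$. Splitting an optimal alignment at the segment boundaries gives

$$\mathrm{LCS}(F,G)\le p(|F|+|G|)+\frac\ell R+\frac{r\ell}R+\frac{2\ell}R+4rR^{2i}.$$

Since $i\le Q-1$, the last term is at most $\ell/R$. ∎

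### Concatenation

Fix $\gamma\in(0,1)$ and take $Q$ with $Q^\gamma\ge8$. A given word in $\{1,\dots,Q\}^k$ has LCS at least $\gamma k$ with at most $4^kQ^{(1-\gamma)k}\le2^{-k}Q^k$ words. Greedy selection therefore gives $2^k$ outer words with pairwise LCS less than $\gamma k$.

Replace each outer symbol $i$ by $Z_i$. The resulting binary words have length $k\ell$ and relative weight $w_1$.

Fix an alignment of two of them. Form a bipartite graph by joining two inner-word positions whenever the alignment matches a letter of one to a letter of the other. The edges form a chain that is nondecreasing in both coordinates, so there are at most $2k$ of them.

Consider first the edges that join equal outer symbols. A matching among these edges gives a common subsequence of the outer words, so a maximal matching has fewer than $\gamma k$ edges. Its endpoints cover all these edges. They therefore account for at most $2\gamma k\ell$ matched pairs of letters.

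For each other edge, apply Lemma 7 to the shortest factors containing its matched letters. These factors are disjoint for different edges. In total, the alignment has length at most

$$\bigl(f(w_1)+2\gamma+2(r+4)/R\bigr)k\ell. \tag{6}$$

By choosing $\gamma$ small and $R$ large, the excess over $f(w_1)$ can be made as small as we wish. In particular, the $2^k$ binary words are then distinct.

### Arbitrary weights and lengths

Given $w\in(0,1)$, choose an admissible $w_1$ and $\theta\in(0,1)$ such that

$$\theta w_1<w,\qquad\theta w_0<1-w,\qquad\theta\bigl(1-f(w_1)\bigr)>1-f(w)-\varepsilon/2 .$$

For $w\in(1/3,2/3)$, take $\theta$ close to 1 and then $w_1$ close to $w$. For $w\le1/3$, take $\theta$ just below $3w$ and then $w_1$ close to $1/3$. The case $w\ge2/3$ is symmetric.

Let $k=\lfloor\theta n/\ell\rfloor$. For large $n$, we can append one common suffix to all codewords so that each has length $n$ and exactly $\lfloor wn\rfloor$ ones.

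Appending the same letter to two words raises their LCS by exactly one, so length minus LCS is unchanged. By (6), this difference is at least $(1-f(w)-\varepsilon)n$ for suitable $\gamma,R$ and large $n$. The code has $2^k=2^{\Omega(n)}$ words, since $\ell$ does not depend on $n$. ∎

## 6. Larger alphabets

Let $\delta_q^*$ be the zero-rate threshold over an alphabet of size $q$. The previous upper bound was $1-(1+2\cdot10^{-40})/q$ [GHL]. The alphabet reduction used there now gives the following.

**Corollary 8.** $\delta_q^*\le1-(4-2\sqrt2)/q$ for every $q\ge2$.

*Proof.* Pass to a subcode, containing at least a $q^{-2}$ fraction of the words, in which all words have the same two most frequent letters. From each word extract a subsequence of length $\lceil2n/q\rceil$ on these letters. If the code has positive rate, then either two of these subsequences coincide or Theorem 1 applies to them. In both cases two codewords have LCS at least $(2-\sqrt2-o(1))\,2n/q$. ∎

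The lower bound of [BGH] is $\delta_q^*\ge1-2/(q+\sqrt q)$. The two bounds coincide for $q=2$. We do not determine the threshold for $q\ge3$.
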